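\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\Af}{\mathbb A_{\mathrm f}}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gm}{\mathfrak m}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Nm}{N}

\begin{document}

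\title{Supersingular cycles and the Bloch--Kato conjecture\\
for Asai representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on an orthogonal Shimura variety of even dimension the
supersingular components at an inert prime, weighted by the representation
numbers of their lattices, add up to zero in the rational Chow group of the
integral model. For Hilbert modular surfaces this produces analogues of the
classes of Flach and Mildenhall. We deduce the rank part of the Bloch--Kato
conjecture, at both near-central points, for the Asai representation of a
general Hilbert newform of weight $(2,2)$, provided that the discriminant of
the field is odd and the level is prime to its conjugate.
\end{abstract}

\bigskip
\noindent{\bf Introduction: Flach classes}
\bigskip

The quotient $\Delta(p\tau)/\Delta(\tau)$ is a modular unit in characteristic
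zero, but on the integral model of $X_0(p)$ its divisor distinguishes the two
components of the fibre at $p$. Flach \cite{Fl} and Mildenhall \cite{Mi}
placed such units on the Hecke correspondences in the square $X$ of a modular
curve. They obtained elements of $\CH^2(X,1)$ whose image under the boundary
map
$$
\partial:\CH^2(X,1)_\QQ\longrightarrow\bigoplus_p\CH_1(X_{\FF_p})_\QQ
$$
is concentrated at one prescribed good prime. These {\bf Flach classes}
annihilate the Selmer group of the symmetric square of an elliptic curve.

Beilinson's conjectures predict that $\partial$ is surjective for every smooth
projective surface over $\QQ$. For a Hilbert modular surface the Picard number
jumps at the inert primes, because there the supersingular locus is a union of
curves (see \cite{TX}). So one has to {\it find global classes whose boundary
consists of supersingular curves at a single prime, and which are seen by a
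given Hilbert newform}. A unit on one modular curve no longer does this.

Let $F$ be a real quadratic field of discriminant $D$, and let $f$ be a Hilbert
newform of weight $(2,2)$, level $\gn$ and trivial character. We call $f$
{\it general} if it has no complex multiplication and is not a twist of its
conjugate under $\mathrm{Gal}(F/\QQ)$. Let $\rho$ be an $\ell$-adic
representation of $G_F$ attached to $f$, with cyclotomic determinant. The
{\it Asai representation} $V$ is the tensor induction of $\rho$ to $G_\QQ$,
twisted by the inverse of the cyclotomic character. It is orthogonal, of
dimension $4$ and of weight $0$. For general $f$ the function $L(V,s)$ is
finite and non-zero at $s=1$, and it has a simple zero at $s=0$. The following
theorem gives the ranks predicted by Bloch and Kato \cite{BK}.

\begin{theorem}\label{main}
Let $f$ be general, let $D$ be odd, and let $\gn$ be prime to its conjugate.
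Then for every prime $\ell\nmid 2D\Nm(\gn)$
$$
H^1_f(\QQ,V)=0\qquad\text{and}\qquad\dim H^1_f(\QQ,V(1))=1.
$$
\end{theorem}

The Flach classes themselves are constructed for all $D$ and $\gn$
(Theorem \ref{flach}). In that generality we obtain slightly less than the
conjecture: $H^1_f(\QQ,V)$ embeds in a sum of local groups at the bad primes,
and these groups need not vanish (Theorem \ref{selmer}). Both results come from
a family of relations between supersingular cycles which holds in every even
dimension (Theorem \ref{relation}).

The Euler system of Lei, Loeffler and Zerbes \cite{LLZ} bounds the Selmer group
of $V$ if its first class is non-zero in $\ell$-adic cohomology. For critical
values this condition can be checked (see \cite{GLZ}). In weight $(2,2)$ there
are no critical values, and as far as we know the condition is open. Patching
gives the vanishing of adjoint Selmer groups in many cases (see \cite{NT},
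\cite{CGH}). The boundary map for Hilbert modular surfaces was studied by
Langer \cite{La}, and Flach classes for base change forms were considered by
Wang \cite{Wa}. See \cite{Sr} for the problem over a local field, and \cite{Ma}
for higher Chow cycles made of Borcherds products.

Our main tool is the theorem of Howard and Madapusi \cite{HM} that the special
cycles on the integral model are the coefficients of a Siegel modular form. It
rests on Borcherds products and on the modularity of symmetric Fourier--Jacobi
series \cite{BR}. We show that the Hecke operator $T(p)$ sends this form to a
sum of theta series with supersingular coefficients, and that $T(p)$ kills
these theta series. As $T(p)$ is diagonalizable, the sum is zero. A similar
nilpotent action at inert primes is known for overconvergent forms of weight
one (see \cite{DLR}).

In \S 1 we compute the primitive special cycles at an inert prime. In \S 2 we
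study $T(p)$ and prove the relations. In \S 3 we construct the Flach classes
and apply them to the Selmer group.

\section{Supersingular cycles at an inert prime}

Let $(L,Q)$ be an even lattice of signature $(n,2)$, where $n=2r-2\ge2$. Let
$\chi$ be the quadratic character of discriminant $(-1)^r\det L$. For a row
$x=(x_1,\dots,x_r)$ of vectors we put $Q(x)=\frac12((x_i,x_j))$, and we write
$T[A]={}^tATA$. The Hilbert modular surfaces correspond to the lattice
$$
L_F=\Bigl\{\begin{pmatrix}a&\nu\\ \nu'&b\end{pmatrix}:\ a,b\in\ZZ,\
\nu\in\mathcal O_F\Bigr\},\qquad Q=\det,
$$
for which $r=2$ and $\det L_F=D$. We fix a finite set of primes $\Sigma$ and
assume one of the following conditions.
\begin{itemize}
\item[(A)] $\Sigma$ contains the prime divisors of $2\det L$.
\item[(B)] $L$ has finite index in $L_F$, the set $\Sigma$ contains the prime
divisors of this index, and $2\in\Sigma$ if $D$ is even.
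\end{itemize}
Then the $\GSpin$ Shimura variety of $L$ has a regular model $\cM$ over
$\ZZ[\Sigma^{-1}]$, a Deligne--Mumford stack of dimension $2r-1$. Let $T$ be a
rational symmetric matrix of size $r$, and let $\mu\in(L^\vee/L)^r$. The finite
unramified $\cM$-stack $\cZ(T,\mu)$ classifies the rows $x$ of special
quasi-endomorphisms which lie in the cosets $\mu$ and satisfy $Q(x)=T$.
\'Etale locally it is cut out by $r$ equations. For all this see \cite{HM}.

\begin{theorem}[Howard--Madapusi \cite{HM}]\label{HM}
There are classes $C(T,\mu)\in\CH^r(\cM)_\QQ$ with the following properties.

{\bf 1.} For every linear map $\lambda:\CH^r(\cM)_\QQ\to\CC$ the series
$$
h_\mu(Z)=\sum_{T\ge0}\lambda(C(T,\mu))\,e^{2\pi i\tr(TZ)}
$$
are the components of a holomorphic Siegel modular form of genus $r$ and weight
$1+n/2=r$ for the Weil representation of $L$.

{\bf 2.} If $T>0$ and $\cZ(T,\mu)$ has pure dimension $r-1$, then $C(T,\mu)$ is
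the class of the cycle $[\cZ(T,\mu)]$.
\end{theorem}

We need the equations of these cycles to first order (see \cite[\S5]{M1}). Let
$u\notin\Sigma$ be a prime not dividing $2\det L$. Put $k=\overline\FF_u$ and
$W=W(k)$. A point $z\in\cM(k)$ determines a self-dual $W$-lattice $H$ of rank
$2r$ and a Frobenius $\sigma$ on $H[1/u]$, with Hodge slopes
$-1,0,\dots,0,1$. The special endomorphisms lie in $H^{\sigma=1}$, and such an
endomorphism is divisible by $u$ if and only if it is so in $H$. Let $e\in H$ be
an isotropic vector which generates the Hodge line modulo $u$, and let
$e_1,\dots,e_n\in e^\perp$ give a basis of $e^\perp/We$. One can write the
completed local ring at $z$ as $W[[t_1,\dots,t_n]]$, with maximal ideal $\gm$,
so that a special endomorphism $x$ deforms exactly to the zero locus of a
function
\begin{equation}\label{eq}
f_x\equiv(x,e)+\sum_{j=1}^n(x,e_j)\,t_j\pmod{\gm^2}.
\end{equation}

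From now on $p\notin\Sigma$ is an odd prime with $\chi(p)=-1$. Thus
$L/pL$ {\it has no totally isotropic subspace of dimension $r$}. We use the
following results of Howard and Pappas \cite{HP}. At every prime $u$ as above
the supersingular locus has dimension at most $r-1$. At $p$ it has pure
dimension $r-1$. Each geometric component $Y$ at $p$ has a smooth dense open
subset $Y^\circ$ on which the special endomorphisms form a locally constant
positive definite lattice of rank $2r$. This lattice is isometric to $L$ at all
primes other than $p$, and $Q/p$ is integral and self-dual on it at $p$.

We write $\Lambda_Y$ for this lattice with the form $Q/p$. Then
$\det\Lambda_Y=\det L$, and the group $\Lambda_Y^\vee/\Lambda_Y$ is identified
with $L^\vee/L$. Put
$$
r_Y(T,\mu)=\#\{x\in\mu+\Lambda_Y^r:\ Q(x)=pT\}.
$$
Conjugate components give the same number, so it is also defined for the
components over $\FF_p$.

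\begin{lemma}\label{dim}
Let $T>0$. Then $\cZ(T,\mu)$ is empty or has pure dimension $r-1$. Those of its
components which lie in the fibre at $p$ are supersingular.
\end{lemma}
\begin{proof}
All components have dimension at least $r-1$, and the generic fibre has
dimension $r-2$. We have to bound the closed fibres.

Let $u\nmid2\det L$, and let $z$ be a non-supersingular point of characteristic
$u$ in the image of $\cZ(T,\mu)$. Choose a basis $x'$ of the special
endomorphisms lying in the rational span of $x$. This can be done so that
$T'=Q(x')$ belongs to a finite set independent of $z$. The Newton--Hodge
decomposition \cite{Ka} gives $H=(H^{\sigma=1}\otimes W)\oplus H'$, with the
Hodge line in $H'/uH'$. Hence $x'_1,\dots,x'_r,e$ are independent modulo $u$.
By (\ref{eq}) the fibre of $\cZ(T',0)$ is smooth of dimension $n-r=r-2$ at
$(z,x')$. So the non-supersingular part of the fibre of $\cZ(T,\mu)$ has
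dimension at most $r-2$. This proves the second claim, and the first one in
case (A).

In case (B) we must show that no component of a closed fibre of $\cM$ carries a
non-zero special endomorphism at its geometric generic point. At every level
prime to the characteristic, the geometric fibres are normal and have the same
connected components as the complex surface (see \cite{DP}, \cite{M2}). For an
auxiliary prime $q$ the monodromy group of each component is therefore open in
$\SO(L\otimes\QQ_q)$. An open subgroup fixes no non-zero vector.
\end{proof}

The next lemma uses the characteristic subspaces of Ogus \cite{Og}. For $n=2$
the vertical components of special cycles were first studied in \cite{KR}.

\begin{lemma}\label{mult}
Let $z\in Y^\circ(k)$, and let $x_1,\dots,x_r\in\Lambda_Y$ be independent
modulo $p$. Then the locus to which they all deform is the completion of $Y$ at
$z$, with its reduced structure.
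\end{lemma}
\begin{proof}
The locus contains $Y$, which has codimension $r$. So it is enough to show that
the $f_{x_i}$ are independent in $\gm/\gm^2$.

Extend (\ref{eq}) linearly to $\Lambda_W=\Lambda_Y\otimes W$. If
$f_x\in\gm^2$, then $x=ae+py$ with $a\in W$, $y\in H$ and $(y,e)\in pW$. Thus
$x\in pH_1$, where
$$
H_1=Wp^{-1}e+\{y\in H:\ (y,e)\in pW\}
$$
is the self-dual neighbour of $H$ defined by the Hodge line. This neighbour is
$\sigma^{-1}H$. It contains $\Lambda_W$, so it lies in $p^{-1}\Lambda_W$, and
$\cK=pH_1/p\Lambda_W$ is a Lagrangian subspace of $\Omega=\Lambda_Y\otimes k$.
The intersection $\cK\cap\sigma\cK$ has codimension one in $\cK$. Since
$H^{\sigma=1}=\Lambda_Y\otimes\ZZ_p$, the space $\cK$ contains no non-zero
$\sigma$-stable subspace. We have to prove that $\cK\cap M=0$, where
$M\subset\Omega$ is the span of the $x_i$.

The space $\cK\cap\sigma^{-1}\cK\cap\dots\cap\sigma^{1-r}\cK$ has codimension
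at most $r-1$ in $\cK$, so it contains a vector $v\ne0$. The vectors
$v,\sigma v,\dots,\sigma^{r-1}v$ are independent, because otherwise their span
would be $\sigma$-stable. Hence they form a basis of $\cK$. The span of all the
$\sigma^iv$ is $\Omega$, since its orthogonal complement is $\sigma$-stable and
lies in $\cK$. Now $M$ is $\sigma$-stable and $\dim\Omega/M=r$. So already the
first $r$ of the vectors $\sigma^iv$ span $\Omega/M$, and
$\Omega=\cK\oplus M$.
\end{proof}

Let $A$ run through the integral matrices of size $r$ with $\det A>0$ and
$pA^{-1}$ integral, modulo $\SL_r(\ZZ)$ on the left. Write $\det A=p^j$. These
classes correspond to the $j$-dimensional subspaces $\ker(A\bmod p)$ of
$\FF_p^r$. For a system of coefficients $a(T,\mu)$ we put
\begin{equation}\label{star}
a^*(T,\mu)=\sum_A(-1)^jp^{j(j-1)/2}\,a(T[A^{-1}],\mu A^{-1}).
\end{equation}
The factor $(-1)^jp^{j(j-1)/2}$ is the M\"obius function of the lattice of
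subspaces. Therefore, if $a$ counts rows of vectors in a lattice, then $a^*$
counts the rows which are independent modulo $p$.

\begin{proposition}\label{prim}
Let $T>0$ be $p$-integral, with $\det T$ a $p$-adic unit. Then
$$
C^*(pT,\mu)=\sum_Y r_Y(T,\mu)\,[Y],
$$
where $Y$ runs through the supersingular components of $\cM_{\FF_p}$.
\end{proposition}
\begin{proof}
By Lemma \ref{dim} we can compute with the cycles $[\cZ]$. Away from $p$, the
$p$-adic realization of the universal row on $\cZ(pT,\mu)$ gives a linear map
from $\FF_p^r$ to a local system with fibre $L/pL$. Its image is totally
isotropic, so its kernel is non-zero. The map $y\mapsto yA$ identifies
$\cZ(pT[A^{-1}],\mu A^{-1})$ with the open and closed substack on which this
kernel contains $\ker(A\bmod p)$. Hence the sum (\ref{star}) of cycles vanishes
away from $p$. By Lemma \ref{dim} it is a combination of the $[Y]$.

If $j>0$, then $T[A^{-1}]$ is not $p$-integral, and the corresponding cycle
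does not meet $Y^\circ$. For $j=0$ there are $r_Y(T,\mu)$ points above each
point of $Y^\circ$. Each of them contributes multiplicity one by
Lemma \ref{mult}, applied after clearing the denominators prime to $p$.
\end{proof}

We shall see that the right hand side is in fact zero.

\begin{theorem}\label{relation}
Let $p\notin\Sigma$ be an odd prime with $\chi(p)=-1$. For all $T$ of size $r$
and all $\mu$ we have
$$
\sum_Y r_Y(T,\mu)\,[Y]=0\quad\text{in}\quad\CH^r(\cM)_\QQ.
$$
\end{theorem}

The proof requires three facts on Siegel modular forms.

\section{The Hecke operator $T(p)$ in weight $r$}

Let $N$ be a positive integer with $4\mid N$ and $p\nmid N$. We denote by
$M_k^{(g)}(N)$ the space of holomorphic modular forms of genus $g$ and weight
$k$ for the principal congruence subgroup $\Gamma(N)$. For integral $k$ the
slash operator is $(h|\gamma)(Z)=\det(CZ+D)^{-k}h(\gamma Z)$, where $(C,D)$ is
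the lower block row of $\gamma$. Let $\delta=\diag(1_g,p1_g)$. We put
$$
h|T(p)=p^{g(g-1)/2}\sum_{\gamma\in\Gamma(N)\backslash\Gamma(N)\delta\Gamma(N)}
h|\gamma .
$$

\begin{lemma}\label{coef}
Let $h_\mu=\sum a(T,\mu)e^{2\pi i\tr(TZ)}$ be the components of a form of genus
$r$ and weight $r$ for the Weil representation of an even lattice with
character $\chi$ and of level dividing $N$. Then
$$
h_\mu|T(p)=\sum_{T\ p\text{-integral}}a^*(pT,\mu)\,e^{2\pi i\tr(TZ)}.
$$
\end{lemma}
\begin{proof}
In level one the cosets are represented by the matrices
$$
\gamma_{A,S}=\begin{pmatrix}1&S\\0&1\end{pmatrix}
\begin{pmatrix}A&0\\0&p\,{}^tA^{-1}\end{pmatrix}.
$$
Here $A$ is as in (\ref{star}), and $S$ runs through the symmetric matrices
with $pS\,{}^tA^{-1}$ integral, modulo the integral ones. There are
$p^{(r-j)(r-j+1)/2}$ classes $S$, and we choose them divisible by $N$. To get
representatives in level $N$ we multiply on the left by an element
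$\beta\in\Sp_{2r}(\ZZ)$ congruent to $\diag(A^{-1},{}^tA)$ modulo $N$. In the
Weil representation
$$
h_\mu|\beta=\chi(\det A)\,h_{\mu A^{-1}}=(-1)^jh_{\mu A^{-1}}.
$$
The matrix $\gamma_{A,S}$ sends the Fourier index $T'$ to $T=T'[A]/p$, with the
factor $p^{-r(r-j)}$. The sum over $S$ retains the terms for which $T$ is
$p$-integral. It remains to note that
$$
\tfrac12r(r-1)-r(r-j)+\tfrac12(r-j)(r-j+1)=\tfrac12j(j-1).\qedhere
$$
\end{proof}

The second fact is classical (compare \cite{Ev}). We include the argument
because we need it for non-cusp forms of small weight.

\begin{lemma}\label{diag}
For integral $k$ the operator $T(p)$ is diagonalizable on $M_k^{(g)}(N)$.
\end{lemma}
\begin{proof}
We use induction on $g$, the case $g=0$ being trivial. The Petersson product is
defined as soon as one of the two forms is cuspidal. The adjoint of $T(p)$ is
the product of $T(p)$ and a diamond operator which commutes with it. Hence
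$T(p)$ is normal on the cusp forms and preserves their orthogonal complement.

Let $\Phi$ be the Siegel operator. The complement is embedded in a sum of
copies of $M_k^{(g-1)}(N)$ by $h\mapsto(\Phi(h|\gamma))_\gamma$, where
$\gamma\in\Sp_{2g}(\ZZ/N\ZZ)$. We have $h|T(p)|\gamma=h|\gamma'|T(p)$ with
$\gamma'=\delta\gamma\delta^{-1}$. Take the matrices $A$ triangular, and
separate them according to whether the last diagonal entry is $1$ or $p$. This
gives the commutation relation of Maass and Zharkovskaya
$$
\Phi(h|T(p)|\gamma)=\bigl(c_1\Phi(h|\gamma')+c_2\Phi(h|\gamma't)\bigr)\big|T(p),
$$
where $c_1,c_2$ are constants and $t$ is a fixed diagonal matrix. The
permutations $\gamma\mapsto\gamma'$ and $\gamma\mapsto\gamma t$ commute. So on
the complement $T(p)$ is the restriction of a polynomial in three commuting
diagonalizable operators.
\end{proof}

The induction in the next proof is of the kind used in \cite{BD}.

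\begin{lemma}\label{det}
Let $k\in\frac12\ZZ$ and $k>(g-1)/2$. Assume that the Fourier coefficients of
$h\in M_k^{(g)}(N)$ vanish at all $T$ whose determinant is a $p$-adic unit.
Then $h=0$.
\end{lemma}
\begin{proof}
Write $h=\sum_m\phi_m(\tau,z)e^{2\pi im\omega}$, where $\omega$ is the last
diagonal entry of $Z$. Let $m>0$ be a $p$-adic unit. If $g=1$, then $\phi_m=0$
by assumption. If $g>1$, the components of the theta decomposition of $\phi_m$
have genus $g-1$, weight $k-1/2$ and level prime to $p$. The coefficient of $h$
at $T$ appears in them at a matrix of determinant $\det T/m$. So $\phi_m=0$ by
induction on $g$.

It follows that $h$ is invariant under $\omega\mapsto\omega+N/p$. Consider the
copy of $\SL_2(\RR)$ which acts on $\omega$, and its subgroup generated by this
translation and $\Gamma(N)$. It contains an element of trace $2+N^2/p$. Hence
it is not commensurable with $\SL_2(\ZZ)$, so it is not discrete, and therefore
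it is dense. Thus $|h|^2\det(\mathrm{Im}\,Z)^k$ is invariant under
$\SL_2(\RR)$. The translations show that $h$ consists of at most one term
$\phi_me^{2\pi im\omega}$. The diagonal matrices give
$a^k|h(\tau,az,a^2\omega)|=|h(\tau,z,\omega)|$ for $a>0$. Letting $a\to0$ we
obtain $h=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{relation}.}
Let $\lambda$ and $h_\mu$ be as in Theorem \ref{HM}. We take for $N$ a common
multiple of $4$ and of the levels of $L$ and of all the $\Lambda_Y$. The theta
series
$$
\Theta_{Y,\mu}(Z)=\sum_T r_Y(T,\mu)\,e^{2\pi i\tr(TZ)}
$$
of $\Lambda_Y$ have weight $r$ and character $\chi$. Since $\chi(p)=-1$, no $r$
independent vectors of $\Lambda_Y/p\Lambda_Y$ span a totally isotropic
subspace. By Lemma \ref{coef} we get
\begin{equation}\label{kill}
\Theta_{Y,\mu}|T(p)=0,
\end{equation}
which is a known case of the Eichler commutation relation. By
Proposition \ref{prim} and Lemma \ref{coef}, the two sides of
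\begin{equation}\label{key}
h_\mu|T(p)=\sum_Y\lambda([Y])\,\Theta_{Y,\mu}
\end{equation}
have the same coefficient at $T$ whenever $\det T$ is a $p$-adic unit. So
(\ref{key}) holds by Lemma \ref{det}. Now (\ref{kill}) gives $h_\mu|T(p)^2=0$,
and Lemma \ref{diag} gives $h_\mu|T(p)=0$. Thus
$\sum_Yr_Y(T,\mu)\lambda([Y])=0$ for all $T$ and all $\lambda$.
\qed
\medskip

\noindent{\bf Remark.} The Chow group here is that of the whole arithmetic
model. The rational functions in the relation therefore have total divisor zero
in the fibres at all the other primes outside $\Sigma$. This is the property
needed for global duality.

\section{Flach classes for Hilbert modular surfaces}

In this section $f$ is general, and $D$ and $\gn$ are arbitrary. We fix a prime
$\ell\nmid2D\Nm(\gn)$ and an isomorphism $\overline\QQ_\ell\cong\CC$, and we
extend coefficients without further mention. Let $a_{\mathfrak u}$ be the Hecke
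eigenvalues of $f$. They satisfy the Ramanujan bound \cite{Bl}. Let $S$ be the
set of prime divisors of $\Nm(\gn)$, together with $2$ if $D$ is even.

On open subgroups, $\rho$ and its conjugate are irreducible and are not twists
of each other. Also $\det V=\chi$. Hence the image of $G_\QQ$ is Zariski dense
in $\Orth(V)$. So we can choose two split primes $u_0,u_1\ge7$ outside
$S\cup\{\ell\}$ at which Frobenius has no eigenvalue $\pm1$ on $V$. Put
$$
\Sigma=S\cup\{u_0,u_1\}.
$$
At an inert prime $p\notin S\cup\{\ell\}$ the eigenvalues of $\Fr_p$ on $V$ are
$1,-1,\alpha,\alpha^{-1}$, where $\alpha+\alpha^{-1}=a_p/p$. Thus $1$ is a
simple eigenvalue if and only if $a_p\ne2p$.

\begin{theorem}\label{flach}
Let $p\notin S\cup\{2,\ell\}$ be an inert prime with $a_p\ne2p$. There is a
class $c_p\in H^1(\QQ,V(1))$, coming from $\CH^2(\overline X,1)$ for a smooth
projective Hilbert modular surface $\overline X$ over $\QQ$, with the following
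properties. It is zero at all primes outside $\Sigma\cup\{\ell,p\}$, it lies in
$H^1_f$ at $\ell$, and it is ramified at $p$.
\end{theorem}
\begin{proof}
{\bf 1.} {\it The supersingular curves.} We are in case (B). The group
$G=\GSpin(L_F\otimes\QQ)$ consists of the elements of $\GL_2(F)$ with rational
determinant. We shall choose a lattice $L\subset L_F$ which differs from $L_F$
only at $S$. We shall also choose a neat subgroup $K$ of the level of $\cM$,
which differs from this level only at $S\cup\{u_0\}$. Let $\cX\to\cM$ be the
corresponding finite \'etale cover, and let $X$ be its generic fibre. The
relations of Theorem \ref{relation} pull back to $\cX$.

Let $\Lambda$ be one of the lattices $\Lambda_Y$, and write $\Orth$, $\SO$ and
$G'$ for the orthogonal, special orthogonal and $\GSpin$ groups of
$\Lambda_\QQ$. Then $G'$ consists of the elements of rational norm in
$B^\times$, where $B$ is the totally definite quaternion algebra over $F$ which
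is split at all finite places. We use the known description of the
supersingular locus of $\cX_{\overline\FF_p}$ (see \cite{BG}, \cite{HP},
\cite{TX}). Its components are indexed by two copies of
$G'(\QQ)\backslash G'(\Af)/K'$, where $K'$ agrees with $K$ away from $p$ and is
hyperspecial at $p$. They are projective lines of self-intersection $-2p$. They
meet transversally, and their dual graph is a quotient of a union of copies of
the tree of $\mathrm{PGL}_2(F_p)$.

The lattice of the component $Y$ with index $b$ is $b\Lambda$. From now on $Q$
denotes the quadratic form of $\Lambda$. For a Schwartz function $\varphi$ on
$(\Lambda\otimes\Af)^2$ and $b\in\Orth(\Af)$ we put
$$
r_{T,\varphi}(b)=\sum_{x\in\Lambda_\QQ^2,\ Q(x)=T}\varphi(b^{-1}x).
$$
If $\varphi$ is the characteristic function of the coset $\mu$, this is
$r_Y(T,\mu)$.
\smallskip

{\bf 2.} {\it The choice of the relation.} We need a representation number
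which is not orthogonal to $f$. This amounts to the non-vanishing of a Yoshida
lift, with control of the level.

\begin{lemma}\label{yoshida}
There is an automorphic form $\phi$ on $\SO(\QQ)\backslash\SO(\Af)$ which is
invariant under $\SO(\Lambda_u)$ for all $u\notin S$, and which has at all
$u\notin S$ prime to $D$ the eigenvalues of $f$ for the Hecke operators
symmetric under $\mathrm{Gal}(F/\QQ)$. Moreover, for suitable $L$, $K$, $T$ and
$\mu$, it defines a function on the geometric components such that
$$
\sum_Yr_Y(T,\mu)\,\phi(Y)\ne0 .
$$
\end{lemma}
\begin{proof}
Consider the Jacquet--Langlands transfer of $f$ to $B^\times$. Its restriction
to $G'(\Af)$ is not zero. Otherwise it would vanish on a subgroup of finite
index cut out by characters of the reduced norm, and the sum of its twists by
these characters would be zero. But the twists are independent, since $f$ has
no complex multiplication. We obtain an irreducible automorphic representation
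$\pi'$ of $\SO$, trivial at infinity. For $u\notin S$ the component $\pi'_u$ is
the spherical constituent of the restriction of the local representation of
$f$.

Take an irreducible automorphic representation $\pi$ of $\Orth$ lying over
$\pi'$. We may twist it by the determinant at any even number of places. By the
choice of $u_0$ we have $\pi_{u_0}\cong\pi_{u_0}\otimes\det$, so the parity is
no restriction. We can therefore arrange that $\pi_\infty$ is trivial and that
$\pi_u$ has an $\Orth(\Lambda_u)$-fixed vector for $u\notin S$. By the
conservation relation \cite{SZ} we can also arrange that $\pi_u$ has a non-zero
theta lift to $\Sp_4$ for $u\in S$.

The local lifts at the other places are non-zero too. This is clear at
infinity, and it is the unramified correspondence for $u\nmid D$ (see
\cite{Ra}). Let $u\mid D$ and $u\notin S$, and let $e\in\Lambda_u$ be primitive
and isotropic. Then $\pi_u$ is the spherical summand of the representation
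induced from the stabilizer of the line of $e$ by an unramified unitary
character $\alpha$ of $\GL_1$. The convergent integral
$$
\int_{\QQ_u^\times}\varphi(t\,b^{-1}e,0)\,\alpha(t)\,|t|\,d^\times t
$$
maps the Weil representation to this induced representation. It sends the
characteristic function of $\Lambda_u^2$ to a non-zero spherical vector, so
$\pi_u$ is a quotient of the Weil representation.

We now use a theorem of Yamana \cite{Ya}. Let a cuspidal representation of the
orthogonal group of a quaternary space have zero theta lifts in genus $0$ and
$1$. Then its lift to $\Sp_4$ is non-zero if all the local lifts are non-zero
and its standard $L$-function does not vanish at $s=1$. In our case the lower
lifts vanish, because the Satake parameter at $u_0$ has no eigenvalue $1$ (see
\cite{Ra}). The standard $L$-function is the Asai $L$-function of $f$, which
does not vanish at $1$ by \cite{Sh}. So the lift is a non-zero cusp form.

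Fix a non-zero $\phi\in\pi$ invariant under a compact open subgroup
$U=\prod U_u$, where for $u\notin S$ the group $U_u$ is the kernel of
$\Orth(\Lambda_u)\to\Orth(\Lambda_u^\vee/\Lambda_u)$. We take $\phi$ spherical
outside $S$. Its translates span $\pi$. Unfolding a non-zero Fourier
coefficient of the lift, we find a plane $P\subset\Lambda_\QQ$ and an element
$b\in\Orth(\Af)$ such that
\begin{equation}\label{period}
\int_{\Orth(P^\perp)(\QQ)\backslash\Orth(P^\perp)(\Af)}\phi(hb)\,dh\ne0.
\end{equation}
Let $x$ be a basis of $P\cap b\Lambda^\vee$, and let $T=Q(x)$. Suppose that
$\varphi$ restricts to the characteristic function of $Ub^{-1}x$ on the quadric
$Q(y)=T$. Then the integral of $r_{T,\varphi}\phi$ over
$\Orth(\QQ)\backslash\Orth(\Af)$ unfolds to a positive multiple of
(\ref{period}).

For $u\notin S$ the orbit $U_ub_u^{-1}x$ consists of all the pairs $y$ which
are independent in $\Lambda_u^\vee/u\Lambda_u^\vee$, are congruent to
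$b_u^{-1}x$ modulo $\Lambda_u$, and satisfy $Q(y)=T$. For self-dual $\Lambda_u$
this is Witt's theorem over a local ring \cite[\S4]{Kn}. For $u\mid D$ write
$\Lambda_u=w^\perp$ in a self-dual lattice of rank $5$, so that $U_u$ is the
stabilizer of $w$. Lift $y$ to this lattice by adding multiples of $w$ which
depend only on the cosets, and apply the same theorem to the primitive triple
formed by the lifts and $w$.

The condition of independence follows from $Q(y)=T$ for almost all $u$. At the
remaining $u\notin S$ we remove it by M\"obius inversion, as in (\ref{star}).
One of the resulting terms has a non-zero integral against $\phi$. So, after
changing $T$, we may assume that $\varphi_u$ is the characteristic function of
a coset of $\Lambda_u^2$ in $(\Lambda_u^\vee)^2$ for all $u\notin S$. For these
$u$ the group $U_u$ contains a reflection. Hence, after translating $\varphi$
and $\phi$ by an element supported at $S$, the integral over
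$\SO(\QQ)\backslash\SO(\Af)$ is non-zero. Finally we shrink $L$ at $S$ until
$\varphi$ is a linear combination of coset functions, we keep one of them, and
we choose $K$ fixing $\phi$.
\end{proof}

Put $\mathcal R=\sum r_Y(T,\mu)[Y]$ and $Y_\phi=\sum\phi(Y)[Y]$. The adjacency
operator of the dual graph is the Hecke operator at $p$, and it acts on $\phi$
by $a_p$. Therefore
\begin{equation}\label{inter}
\mathcal R\cdot Y_\phi=(a_p-2p)\sum_Yr_Y(T,\mu)\,\phi(Y)\ne0.
\end{equation}

{\bf 3.} {\it The cusps.} By Theorem \ref{relation} we have
$\mathcal R=\mathrm{div}\,\xi$, where $\xi$ is a rational linear combination of
rational functions on two-dimensional integral subschemes of $\cX$. Take the
closures of their generic fibres in the minimal compactification of $X$. Then
$\xi$ has a divisor supported on the cusps.

Let $T_1$ be the product of the Hecke operators at the two primes over $u_1$.
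It is a finite \'etale correspondence on $\cX$, and it extends to a finite
correspondence on the minimal compactification of $X$. On the cusps it acts as
a sum of four permutations with multiplicities $1,u_1,u_1,u_1^2$. So its
eigenvalues there have absolute value at least $u_1^2-2u_1-1>4u_1$. Its
eigenvalue on $\phi$ has absolute value at most $4u_1$. Choose $t\in\ZZ[T_1]$
which kills the cusps and does not kill $\phi$, and replace $\xi$ and
$\mathcal R$ by $t\xi$ and $t\mathcal R$. Since $T_1$ is self-adjoint, we still
have $\mathcal R\cdot Y_\phi\ne0$.

Let $\overline\cX$ be a regular projective toroidal compactification of $\cX$
over $\ZZ[\Sigma^{-1}]$, with generic fibre $\overline X$ (see \cite{M2}). It is
smooth at the primes not dividing $D$. We choose it so that each boundary
component is a smooth family of rational curves over a ring of
$\Sigma$-integers. On $\overline\cX$ the difference
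$\mathrm{div}\,\xi-\mathcal R$ is a one-cycle in the boundary. Its generic
fibre has degree zero on each of the cycles of rational curves over the cusps.
Hence it is equivalent, with rational coefficients, to a sum of fibres of
boundary components. These fibres are torsion, since class groups are finite.
Thus $\mathcal R=0$ in $\CH_1(\overline\cX)_\QQ$. The localization sequence
gives an element
$$
\overline\xi\in\CH^2(\overline X,1)_\QQ
$$
whose boundary is $\mathcal R$ at $p$ and is zero at all the other primes
outside $\Sigma$.
\smallskip

{\bf 4.} {\it The Galois class.} Put
$\mathcal H=H^2(\overline X_{\overline\QQ},\overline\QQ_\ell(1))$, and identify
it with the cohomology of the fibre at $p$. The class of $Y_\phi$ lies in the
interior cohomology, in the eigenspace $\mathcal H_f$ for the operators of
Lemma \ref{yoshida} away from $p$ and $\Sigma$. By \cite{BL} this eigenspace is
a sum of copies of $V$. The cup product gives an equivariant map
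$\mathcal H\to\mathcal H_f^\vee$, and $V$ is self-dual. So by (\ref{inter})
there is an equivariant map $\mathrm{pr}:\mathcal H\to V$ which is non-zero on
the class of $\mathcal R$.

Let $c_p$ be the image under $\mathrm{pr}$ of the \'etale regulator of
$\overline\xi$ in $H^1(\QQ,\mathcal H(1))$. Its residue at $p$ is, up to sign,
the image of the class of $\mathcal R$ (see \cite{Fl}, \cite{LS}). So $c_p$ is
ramified at $p$. At any other prime $u\notin\Sigma$ the element $\overline\xi$
extends to the regular proper scheme $\overline\cX_{\ZZ_u}$. If $u\ne\ell$, its
regulator comes from
$$
H^3(\overline\cX_{\ZZ_u},\QQ_\ell(2))=H^3(\overline\cX_{\FF_u},\QQ_\ell(2)),
$$
and this group is zero by weights. At $\ell$ the model is smooth and proper,
and the regulator of an integral class lies in $H^1_f$ (see \cite{Ni},
\cite{Be}).
\end{proof}

We now apply the duality argument of Flach \cite{Fl}, with rational
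coefficients.

\begin{theorem}\label{selmer}
Let $f$ be general and $\ell\nmid2D\Nm(\gn)$. Then the localization map
$$
H^1_f(\QQ,V)\longrightarrow\bigoplus_{u\in S}H^1_f(\QQ_u,V)
$$
is injective. In particular $H^1_f(\QQ,V)=0$ if $H^0(\QQ_u,V)=0$ for all
$u\in S$.
\end{theorem}
\begin{proof}
For $u\ne\ell$ the groups $H^1_f(\QQ_u,V)$ and $H^0(\QQ_u,V)$ have the same
dimension. So the second claim follows from the first, and a class in the
kernel is trivial at all the primes of $\Sigma$. Let $s$ be a cocycle
representing such a class, and let $p$ be as in Theorem \ref{flach}.

The sum of the local Tate pairings of $s$ and $c_p$ is zero. The terms at
$\Sigma$ vanish because of $s$. The term at $\ell$ vanishes because both
classes lie in $H^1_f$. All the other terms except the one at $p$ vanish
because of $c_p$. Hence the term at $p$ is zero. Up to sign, it is the scalar
product of $s(\Fr_p)$ with the residue of $c_p$. This residue spans the line
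$V^{\Fr_p}$, so $s(\Fr_p)\in(\Fr_p-1)V$.

Let $\mathcal U$ be the set of all $\gamma\in G_\QQ\setminus G_F$ which have
$1$ as a simple eigenvalue on $V$. It is open, and it is non-empty by Zariski
density. On $\mathcal U$ the condition
\begin{equation}\label{cheb}
s(\gamma)\in(\gamma-1)V
\end{equation}
is closed and invariant under conjugation. We have proved it for the Frobenius
elements in $\mathcal U$ at almost all primes. By the Chebotarev theorem it
holds on the whole of $\mathcal U$.

Let $J\subset G_F$ be the kernel of the action on $V$, and fix
$\gamma\in\mathcal U$. For $\tau\in J$ we have $\tau\gamma\in\mathcal U$ and
$s(\tau\gamma)=s(\tau)+s(\gamma)$. By (\ref{cheb}) the span of $s(J)$ lies in
the hyperplane $(\gamma-1)V$. This span is stable under $G_\QQ$ and $V$ is
irreducible, so $s(J)=0$. Thus the class of $s$ lies in $H^1(G_\QQ/J,V)$. The
Lie algebra of the $\ell$-adic Lie group $G_\QQ/J$ acts absolutely irreducibly
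and lies in $\mathfrak{so}(V)$, so it is semisimple. By Lazard's comparison
theorem and Whitehead's lemma we have $H^1(G_\QQ/J,V)=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Under the assumptions every $u\in S$ splits as $\mathfrak u\mathfrak u'$, with
$\rho$ ramified at $\mathfrak u$ and unramified at $\mathfrak u'$. Since
$\det\rho$ is unramified, $\rho$ has inertia invariants at $\mathfrak u$ only if
the local component of $f$ is an unramified twist of the Steinberg
representation. In that case the eigenvalues of Frobenius on the inertia
invariants of $V$ have absolute value $u^{\pm1/2}$. So $H^0(\QQ_u,V)=0$ in all
cases, and Theorem \ref{selmer} gives $H^1_f(\QQ,V)=0$.

The Hodge numbers of $V$ are $1,2,1$, and complex conjugation has trace zero.
Neither $V$ nor $V(1)$ has invariants. Poitou--Tate duality therefore gives
$$
\dim H^1_f(\QQ,V(1))-\dim H^1_f(\QQ,V)
=\dim\frac{D_{\rm dR}(V(1))}{\mathrm{Fil}^0}-\dim H^0(\RR,V(1))=3-2.
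$$
This proves the second formula.
\qed
\medskip

\noindent{\bf Example.} Elliptic curves over real quadratic fields are modular
\cite{FLS}. Let $E$ be such a curve, with $D$ odd and with conductor prime to
its conjugate. If $E$ has a prime of multiplicative reduction, then its newform
is general, and Theorem \ref{main} applies. For the curves over $\QQ(\sqrt5)$
whose conductor has norm $31$ it holds for all $\ell\ne2,5,31$.

\end{document}
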